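\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Dart}{\mathop{\mathrm{Dart}}}
\newcommand{\cir}{\mathop{\mathrm{circ}}}
\newcommand{\dist}{\mathop{\mathrm{dist}}}

\title[Circumference of vertex-transitive digraphs]{On the circumference of vertex-transitive digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the length of a longest directed cycle in a connected vertex-transitive digraph of order $n$. The best lower bound so far, due to Li and Methuku, is of order $\sqrt n$. We prove a lower bound of order $n/(\log n)^{42}$, with no assumption on the valence. This solves the directed version of Babai's long cycle problem up to a polylogarithmic factor. The main tool is a construction, resembling the correspondence of Poto\v{c}nik and \v{S}parl between graphs of alternating cycles and dart graphs, which allows us to turn an Euler tour of an auxiliary digraph into a long directed cycle.
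\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

This paper is concerned with long directed cycles in finite connected vertex-transitive digraphs. Our digraphs have at least two vertices and have neither loops nor parallel arcs. A pair of opposite arcs is allowed and counts as a directed cycle of length $2$. The length of a longest directed cycle of a digraph $\Gamma$ is called its {\em circumference} and is denoted by $\cir(\Gamma)$.

Motivated by the Hamiltonicity problem of Lov\'asz, Babai~\cite{Bab} proved in 1979 that a connected vertex-transitive graph of order $n\ge3$ has a cycle of length $\Omega(\sqrt n)$. This was recently improved to $n^{1-o(1)}$ by Li and Methuku~\cite{LMnear} and, independently, by Buci\'c, Christoph, Pokrovskiy and Steiner (see the note in~\cite{LMnear}), and to $\Omega(n)$ by Ma and Zhao~\cite{MZ}.

Much less is known about digraphs. Infinitely many connected vertex-transitive digraphs are not Hamiltonian~\cite{TE}, and in infinitely many of them every directed cycle misses at least $n/12$ vertices~\cite{LMdir}. The problem of how long a directed cycle can be guaranteed was taken up by Buci\'c, Hendrey, Mohar, Steiner and Yepremyan~\cite{BHMSY}, who obtained the bound $\Omega(n^{1/3})$. The best bound known to us is $\Omega(\sqrt n)$, due to Li and Methuku~\cite{LMdir}. These results leave the correct exponent anywhere between $1/2$ and $1$.

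\begin{question}
\label{que:main}
Does every connected vertex-transitive digraph of order $n$ contain a directed cycle of length $n^{1-o(1)}$?
\end{question}

We show that the answer is affirmative, and that the loss is at most polylogarithmic. All logarithms without a subscript are natural.

\begin{theorem}
\label{the:main}
There is an absolute constant $c>0$ such that every connected vertex-transitive digraph $\Gamma$ of order $n$ satisfies $\cir(\Gamma)\ge cn/(\log n)^{42}$.
\end{theorem}

The undirected proofs are free to traverse an edge in either direction, while in a digraph the way back along a single arc may be very long. We get around this with a construction that has an analogue in the theory of half-arc-transitive graphs. Poto\v{c}nik and \v{S}parl~\cite{PS} showed that a connected tetravalent graph with a half-arc-transitive group of radius $3$ and attachment number $2$ is the dart graph of its graph of alternating cycles (these notions build on~\cite{HW,Mar}). In their correspondence, vertices which share out-neighbours are gathered into one vertex of a smaller graph $\Lambda$. The original vertices become the darts of $\Lambda$, and the original arcs become pairs of consecutive darts.

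A general vertex-transitive digraph has no such exact structure, but it has an approximate one. If directed walks of a suitable length take the place of arcs, then any two nearby vertices share most of their out-neighbours. We gather nearby vertices into cells, construct an Eulerian multidigraph $\Lambda$ on the cells, and represent the dart digraph of $\Lambda$ in $\Gamma$. This yields the next theorem, proved in Section~\ref{sec:dart}. Here and below, $\beta(r)$ is the number of vertices in a ball of radius $r$ of the underlying graph of $\Gamma$.

\begin{theorem}
\label{the:fast}
There are absolute constants $c_1,C_1>0$ with the following property. If $\Gamma$ is a connected vertex-transitive digraph of order $n$ and $r$ is a positive integer with $\beta(r)\ge C_1r^2(\log n)^6$, then $\cir(\Gamma)\ge c_1n/(r^2(\log n)^5)$.
\end{theorem}

The digraphs which escape Theorem~\ref{the:fast} have less than cubic growth. In Section~\ref{sec:slow} we treat them by finding a directed cycle which winds around a circle or a two-dimensional torus.

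\begin{theorem}
\label{the:slow}
There is an absolute constant $c_2>0$ with the following property. If $\Gamma$ is a connected vertex-transitive digraph of order $n$ and $r$ is a positive integer with $\beta(r)\le c_2\min\{(r/\log n)^3,\sqrt n\}$, then $\cir(\Gamma)\ge c_2rn/\beta(r)^2$.
\end{theorem}

Several ingredients have been used before. From the undirected work~\cite{LMnear} we take the use of the structure theorem of Tessera and Tointon~\cite{TT}, as well as the device of separating random short paths by the local lemma, with vertex-transitivity bounding the load on a vertex. Obtaining a connected Eulerian digraph by sampling and then applying Hoffman's theorem is a technique from the asymmetric travelling salesman problem~\cite{AGMOS,GHJS}. The relation between primitive lattice vectors and directed cycles on a torus was exploited by Curran and Witte~\cite{CW}.

We do not obtain a linear bound, and so the directed analogue of the theorem of Ma and Zhao remains open.

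\section{Directed walks in vertex-transitive digraphs}
\label{sec:walks}

From now on $\Gamma$ is a connected vertex-transitive digraph of order $n$ with vertex set $V$. Its in-valence equals its out-valence, and so it is strongly connected. Distances, denoted by $\dist$, are always measured in the underlying graph. We write $B_t(x)$ for the set of vertices that can be reached from $x$ by a {\em directed} walk of length at most $t$, and $\sigma(t)$ for the size of this set. The constants implied by $O(\cdot)$ and $\Omega(\cdot)$ are absolute.

All our long cycles will come from the following observation, which holds in any digraph.

\begin{proposition}
\label{pro:wind}
Let $(v_0,v_1,\ldots,v_k=v_0)$ be a closed directed walk, let $\ell>0$, and let $\varphi$ map the vertices of the walk to $\RR/\ell\ZZ$. Suppose that $\delta_1,\ldots,\delta_k\in[-2,2]$ have a nonzero sum and satisfy $\varphi(v_i)-\varphi(v_{i-1})=\delta_i+\ell\ZZ$ for all $i$. Then the digraph has a directed cycle of length at least $\ell/2$.
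\end{proposition}

\begin{proof}
The steps of the walk can be partitioned into directed cycles. The sum of the $\delta_i$ over each of these cycles lies in $\ell\ZZ$, and at least one of the sums is nonzero.
\end{proof}

\subsection{Common out-neighbours}

We first make precise the claim that nearby vertices share most of their out-neighbours.

\begin{proposition}
\label{pro:funnel}
Let $n\ge3$ and let $\rho$ be a positive integer. There are positive integers $t\le4\rho\log n$ and $t'\le16\rho(\log n)^2$ and vertices $x,z$ such that the set
$$W(x,z)=\{w\in B_t(x)\colon z\in B_{t'}(w)\}$$
satisfies $|W(x,z)\cap B_t(u)|\ge\sigma(t)/3$ for every vertex $u$ with $\dist(u,x)\le\rho$.
\end{proposition}

\begin{proof}
Let $q$ be a positive integer. There is a positive integer $s\le\lceil3q\log n\rceil\le4q\log n$ with $\sigma(s-1)\ge(1-\frac1{3q})\sigma(s)$, since otherwise $1=\sigma(0)<e^{-\log n}n=1$. If $(u,v)$ is an arc, then $B_{s-1}(v)\subseteq B_s(u)\cap B_s(v)$. Hence both $B_s(u)\setminus B_s(v)$ and $B_s(v)\setminus B_s(u)$ have size at most $\sigma(s)/(3q)$. Summing along a path of the underlying graph gives
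\begin{equation}
\label{eq:close}
|B_s(u)\setminus B_s(v)|\le\sigma(s)/3\qquad\text{whenever }\dist(u,v)\le q.
\end{equation}

Let $t$ be such an $s$ for $q=\rho$, and let $t'$ be such an $s$ for $q=t$. Fix a vertex $x$. By~\eqref{eq:close}, for every $w\in B_t(x)$ at least two thirds of the vertices of $B_{t'}(x)$ lie in $B_{t'}(w)$. By averaging, some $z\in B_{t'}(x)$ satisfies $|W(x,z)|\ge2\sigma(t)/3$. If $\dist(u,x)\le\rho$, then~\eqref{eq:close} shows that at most $\sigma(t)/3$ vertices of $W(x,z)$ lie outside $B_t(u)$.
\end{proof}

\subsection{Links}

Let $\cO$ be the $\Aut(\Gamma)$-orbit of the ordered pair $(x,z)$ from Proposition~\ref{pro:funnel}. Every pair in $\cO$ satisfies the conclusion of that proposition. Put $T=22\rho(\log n)^2$, so that $t+t'+2\le T$. By a {\em random geodesic} from $u$ to $v$ we mean a uniformly chosen shortest directed path from $u$ to $v$.

With each $e=(x,z)\in\cO$ we associate two random paths. The first is a random geodesic from a uniformly chosen vertex of $W(x,z)$ to $z$. The second is a random geodesic from $z$ to a uniformly chosen vertex of $B_t(z)$. Let $F_e(v)$ be the expected number of these two paths that contain the vertex $v$, and for $e,f\in\cO$ let
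$$\omega(e,f)=\sum_{v\in V}F_e(v)F_f(v).$$

\begin{proposition}
\label{pro:link}
With the above notation the following hold.
\begin{itemize}
\item[(i)] For every $e\in\cO$, the average of $\omega(e,f)$ over $f\in\cO$ is at most $T^2/n$.
\item[(ii)] If $e=(x,z)$ and $f=(x',z')$ lie in $\cO$ and $\dist(z,x')\le\rho$, then there is a random directed walk from $z$ to $z'$ which contains each vertex $v$ with probability at most $3F_e(v)+3F_f(v)$.
\end{itemize}
\end{proposition}

\begin{proof}
We have $\sum_vF_f(v)\le T$, and $F_{gf}(gv)=F_f(v)$ for all $g\in\Aut(\Gamma)$. The average of $F_f(v)$ over $f\in\cO$ is therefore independent of $v$, and so it is at most $T/n$. This gives (i).

For (ii), choose $w$ uniformly in $W(x',z')\cap B_t(z)$. Follow a random geodesic from $z$ to $w$, and then one from $w$ to $z'$. By Proposition~\ref{pro:funnel}, the set from which $w$ is chosen makes up at least a third of $B_t(z)$ and at least a third of $W(x',z')$. The two geodesics thus contain $v$ with probabilities at most $3F_e(v)$ and $3F_f(v)$, respectively.
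\end{proof}

We call the random walk in (ii) a {\em link} from $e$ to $f$.

\section{The dart digraph and proof of Theorem~\ref{the:fast}}
\label{sec:dart}

In this section we assume that $\beta=\beta(r)\ge C_1r^2(\log n)^6$, where $C_1$ is sufficiently large. Since $n\ge\beta$, the order $n$ is then large as well. We use the notation of Section~\ref{sec:walks} with $\rho=19r$, so that $T=418r(\log n)^2$.

\subsection{The multidigraph of cells}

Choose a maximal set of vertices at pairwise distance greater than $2r$, and assign each vertex of $\Gamma$ to a nearest member of this set. This partitions $V$ into {\em cells}. Each cell contains a ball of radius $r$, and any two of its vertices are at distance at most $4r$.

Call two cells adjacent if an arc joins them. The resulting graph is connected, and so by a theorem of Sekanina~\cite{Sek} the cells can be listed as $A_1,\ldots,A_m$ with consecutive cells at distance at most $3$ in this graph. Two vertices in the same cell or in consecutive cells are then at distance at most $16r+3\le\rho$.

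Let $b=\lfloor\beta/2\rfloor\ge\beta/3$. As every cell has at least $2b$ vertices, there is a permutation $\tau$ of $V$ with $\tau^2=1$ which, for each $i<m$, interchanges $b$ vertices of $A_i$ with $b$ vertices of $A_{i+1}$, and which fixes all remaining vertices.

Let $\cD=\cO\times\{0,1\}$, and let $\mu$ be the uniform probability measure on $\cD$. We view $(x,z,\varepsilon)\in\cD$ as a {\em dart} whose {\em tail} is the cell of $\tau^\varepsilon(x)$ and whose {\em head} is the cell of $z$. We extend $F$, $\omega$ and links to darts by ignoring $\varepsilon$. If the head of $e=(x,z,\varepsilon)$ is the tail of $f=(x',z',\varepsilon')$, then $z$ and $x'$ lie in the same cell or in consecutive cells. Hence there is a link from $e$ to $f$.

For a nonempty proper subset $S$ of $V$ which is a union of cells, let $U(S)$ be the set of darts with tail inside $S$ and head outside $S$. Let $j(S)\ge1$ be the number of indices $i<m$ for which exactly one of $A_i$, $A_{i+1}$ lies in $S$. We claim that
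\begin{equation}
\label{eq:cut}
\mu(U(S))=\mu(U(V\setminus S))\ge\frac{j(S)\beta}{6n}.
\end{equation}
For a random dart, each of $x$, $\tau^\varepsilon(x)$ and $z$ is uniformly distributed on $V$, which gives the equality. There are $2bj(S)$ vertices $x$ that are separated from $\tau(x)$ by $S$. For each pair $(x,z)\in\cO$ with such an $x$, exactly one value of $\varepsilon$ gives a dart in $U(S)\cup U(V\setminus S)$. Thus $2\mu(U(S))\ge bj(S)/n$, proving~\eqref{eq:cut}.

A multidigraph, in which loops are allowed, is {\em Eulerian} if it is connected and every vertex has equal in- and out-valence.

\begin{proposition}
\label{pro:euler}
There are darts $f_1,\ldots,f_k\in\cD$, where $k\ge5$ and $k=\Omega(n/(T^2\log n))$, which form an Eulerian multidigraph $\Lambda$ on the set of cells and satisfy
\begin{equation}
\label{eq:load}
\sum_{j\ne i}\omega(f_i,f_j)\le\frac1{300}\qquad\text{for all }i.
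\end{equation}
\end{proposition}

\begin{proof}
Put $\theta=1/(900\log n)$ and let $M$ be the largest multiple of $4$ not exceeding $\theta n/(8T^2)$. Since $C_1$ is large, we have
$$\frac{\theta n}{16T^2}\le M\le n\qquad\text{and}\qquad M\ge\frac{M\beta}{n}\ge1200\log n.$$
For $e\in\cD$ let $H(e)=\{f\in\cD\colon\omega(e,f)>\theta\}$. Proposition~\ref{pro:link}(i) and Markov's inequality give $\mu(H(e))\le T^2/(\theta n)\le1/(8M)$.

Choose $e_1,\ldots,e_M\in\cD$ independently according to $\mu$. Call an index $i$ {\em early} if $i\le M/4$, and {\em kept} if $e_i\notin H(e_j)$ for all $j<i$. Fix $U\subseteq\cD$ and let $p=\mu(U)$. We claim that, with probability at least $1-4e^{-Mp/96}$, the indices $i$ with $e_i\in U$ include
\begin{itemize}
\item[(a)] at most $Mp/2$ early ones,
\item[(b)] at least $Mp/2$ kept ones, and
\item[(c)] at least $Mp/8$ which are both early and kept.
\end{itemize}

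We use the following Chernoff bounds for a sum $X$ of independent random variables with values in $[0,1]$: $\Pr(X\ge2a)\le e^{-a/3}$ if $\mathbb EX\le a$, and $\Pr(X\le\frac23\mathbb EX)\le e^{-\mathbb EX/18}$. The first shows that (a) fails with probability at most $e^{-Mp/12}$.

The variables $Y_i=M\mu(U\cap H(e_i))$ are independent and take values in $[0,1]$. Since $\omega$ is symmetric, $\mathbb EY_i=M\sum_{f\in U}\mu(f)\mu(H(f))\le p/8$. Hence $\sum_iY_i\le Mp/4$, except with probability at most $e^{-Mp/24}$. Let $I_i=1$ if $i$ is kept and $e_i\in U$, or if $\sum_{j<i}Y_j>Mp/4$, and let $I_i=0$ otherwise. When $\sum_{j<i}Y_j\le Mp/4$, the sets $H(e_j)$ with $j<i$ cover a part of $U$ of measure at most $p/4$. Thus $\Pr(I_i=1\mid e_1,\ldots,e_{i-1})\ge3p/4$ in every case. It follows that $I_1+\cdots+I_l$ stochastically dominates a binomial variable with parameters $l$ and $3p/4$. It is therefore at least $lp/2$, except with probability at most $e^{-lp/24}$. Taking $l=M$ and $l=M/4$ proves the claim.

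We apply the claim to $U=\cD$ and to all the sets $U(S)$. There are at most $2n^j$ sets $S$ with $j(S)=j$, and by~\eqref{eq:cut} each of them satisfies $M\mu(U(S))/96\ge2j\log n$. The total probability of failure is thus at most $4e^{-M/96}+8\sum_{j\ge1}n^{-j}<1/2$.

Next, let $X_i=\sum_{j\ne i}\min\{\omega(e_i,e_j)/\theta,1\}$. Given $e_i$, this is a sum of independent variables with values in $[0,1]$, and its mean is at most $MT^2/(\theta n)\le1/8$. Hence $\mathbb E\exp(X_i)\le\exp((e-1)/8)<2$, and so $\Pr(X_i>3\log n)\le2n^{-3}$. We may therefore fix an outcome in which (a), (b) and (c) hold for all the sets considered and $X_i\le3\log n$ for all $i$. Distinct kept indices $i,j$ satisfy $\omega(e_i,e_j)\le\theta$. Since $3\theta\log n=1/300$, the darts of any set of kept indices satisfy~\eqref{eq:load}.

Finally, consider the multidigraph on the cells which has the dart $e_i$ for each kept index $i$. Give every dart the upper bound $1$. Give it the lower bound $1$ if its index is early, and $0$ otherwise. Hoffman's theorem~\cite[Theorem~11.2]{Sch} states that an integral circulation within given integral bounds exists if, for every set of vertices, the sum of the lower bounds on the entering darts is at most the sum of the upper bounds on the leaving darts. For a union of cells $S$ this condition follows from (a) for $U(V\setminus S)$, from (b) for $U(S)$, and from the equality in~\eqref{eq:cut}.

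Let $\Lambda$ consist of the darts on which such a circulation has value $1$. Then every cell has equal in- and out-valence in $\Lambda$, and $\Lambda$ contains all darts with an early kept index. By (c) for the sets $U(S)$ it is connected, and by (c) for $\cD$ it has at least $M/8$ darts.
\end{proof}

\subsection{From the dart digraph back to $\Gamma$}

The {\em dart digraph} $\Dart(\Lambda)$ has the darts of $\Lambda$ as its vertices, with an arc from $e$ to $f$ whenever the head of $e$ is the tail of $f$. A vertex $(x,z,\varepsilon)$ of $\Dart(\Lambda)$ is represented in $\Gamma$ by $z$, and an arc of $\Dart(\Lambda)$ is represented by a link. An Euler tour of $\Lambda$ is a directed Hamilton cycle of $\Dart(\Lambda)$. We number the darts $f_i=(x_i,z_i,\varepsilon_i)$ along such a tour, with indices modulo $k$.

\begin{proposition}
\label{pro:back}
The digraph $\Gamma$ has a directed cycle of length at least $k/2$.
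\end{proposition}

\begin{proof}
For each $i$ choose, independently, a link $Q_i$ from $f_i$ to $f_{i+1}$. For $j\notin\{i-1,i,i+1\}$ let $E_{ij}=E_{ji}$ be the event that $Q_i$ and $Q_j$ have a common vertex. By Proposition~\ref{pro:link}(ii),
$$\Pr(E_{ij})\le9\sum_{i'\in\{i,i+1\}}\ \sum_{j'\in\{j,j+1\}}\omega(f_{i'},f_{j'}).$$
Here $i'\ne j'$ in every term, and so~\eqref{eq:load} gives $\sum_j\Pr(E_{ij})\le36/300$ for each $i$.

The event $E_{ij}$ is mutually independent of the events involving neither $i$ nor $j$. The remaining events, including $E_{ij}$ itself, have total probability at most $72/300<1/4$. Under this condition the local lemma~\cite[Lemma~5.1.1]{AS}, with weight $2\Pr(E)$ on each event $E$, shows that all the events can be avoided. We thus obtain a closed directed walk $Q_1Q_2\cdots Q_k$ in which only cyclically consecutive links meet.

For each vertex $v$ of this walk choose $\varphi(v)\in\ZZ/k\ZZ$ such that $v$ lies on $Q_{\varphi(v)}$. For an integer $i$ and a vertex $v$ of $Q_i$, let $\varphi_i(v)$ be the representative of $\varphi(v)$ in $\{i-1,i,i+1\}$. For $1\le i\le k$, assign to each step $(u,v)$ of $Q_i$ the number $\varphi_i(v)-\varphi_i(u)\in[-2,2]$. The integers $\varphi_i(z_{i+1})$ and $\varphi_{i+1}(z_{i+1})$ are congruent modulo $k$ and differ by at most $3$, so they are equal. The assigned numbers therefore add up to $\varphi_{k+1}(z_1)-\varphi_1(z_1)=k$, and Proposition~\ref{pro:wind} applies with $\ell=k$.
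\end{proof}

Since $T=418r(\log n)^2$, Propositions~\ref{pro:euler} and~\ref{pro:back} together prove Theorem~\ref{the:fast}.

\section{Digraphs of slow growth and proof of Theorem~\ref{the:slow}}
\label{sec:slow}

In this section we assume that $\beta=\beta(r)\le c_2\min\{(r/\log n)^3,\sqrt n\}$, where $c_2$ is sufficiently small. The numbers $r$, $n$ and $n/\beta^2$ are then as large as we wish, and $\beta\le r^3$. The implied constants below do not depend on $c_2$. We need the following special case of a theorem of Tessera and Tointon.

\begin{theorem}[{\cite[Corollary~2.4]{TT}}]
\label{the:TT}
There are positive integers $K$ and $r_0$ with the following property. Let $G$ be a vertex-transitive group of automorphisms of a finite connected graph whose balls of some radius $r\ge r_0$ have at most $r^3$ vertices. Then $G$ has a normal subgroup $H$ such that any two vertices of an $H$-orbit are at distance at most $r/2$, and such that the permutation group induced by $G$ on the set of $H$-orbits has point stabilisers of order at most $K$ and a nilpotent subgroup of class and index at most $K$.
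\end{theorem}

We apply this to $\Aut(\Gamma)$, acting on the underlying graph of $\Gamma$. Let $h$ be the common size of the $H$-orbits and let $N$ be the nilpotent subgroup. Let $\Delta$ be the quotient digraph: its vertices are the $H$-orbits, and it has an arc from one orbit to another whenever $\Gamma$ does. Then $\Delta$ is strongly connected, $N$ has at most $K$ orbits on $V(\Delta)$, and $n/(hK)\le|N|\le Kn$.

If $(P,P')$ is an arc of $\Delta$, then every vertex of $P$ has an out-neighbour in $P'$ and every vertex of $P'$ has an in-neighbour in $P$. We can thus follow a directed cycle of $\Delta$ in $\Gamma$ until a vertex repeats, and this shows that $\cir(\Gamma)\ge\cir(\Delta)$.

Fix a vertex $o$ of $\Delta$ and put $\|g\|=\dist(o,go)$ for $g\in N$. Note that $\|gg'\|\le\|g\|+\|g'\|$ and $\|g^{-1}\|=\|g\|$. The preimage of a ball of radius $r/2$ in $\Delta$ lies in a ball of radius $r$ in $\Gamma$, and so
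\begin{equation}
\label{eq:ball}
|\{g\in N\colon\|g\|\le r/2\}|\le K\beta/h.
\end{equation}
Call $g\in N$ {\em short} if $\Delta$ has a directed walk of length at most $2K$ from $o$ to $go$.

\subsection{A large abelian section}

Let $Y$ be the subgroup of $N$ generated by the derived subgroup $N'$ and all vertex stabilisers of $N$. Put $A=N/Y$. The stabilisers fall into at most $K$ conjugacy classes, and so $|Y:N'|\le K^K$.

\begin{proposition}
\label{pro:abelian}
There are short elements $a,b\in N$ whose images generate a subgroup of $A$ of order $\Omega(n/\beta)$.
\end{proposition}

\begin{proof}
We first show that the short elements generate $N$. Elements fixing $o$ are short. For any other $g\in N$ take a directed walk $(v_0,\ldots,v_l)$ from $o$ to $go$. The quotient of $\Delta$ by $N$ is strongly connected and has at most $K$ vertices. Hence there are $p_i,q_i\in N$, with $p_0=1$ and $p_l=g$, and directed walks of length less than $K$ from $p_io$ to $v_i$ and from $v_i$ to $q_io$. Both $p_{i-1}^{-1}q_i$ and $p_i^{-1}q_i$ are short. So every $p_{i-1}^{-1}p_i$, and hence $g$, lies in the group generated by the short elements.

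Let $N=\gamma_1\ge\gamma_2\ge\cdots$ be the lower central series. By a {\em commutator of weight $j$} we mean a left-normed commutator $[s_1,\ldots,s_j]$ of short elements, where $1\le j\le K$. These commutators generate $\gamma_j$ modulo $\gamma_{j+1}$, and each has norm $O(1)$. We can therefore choose a positive integer $R=\Omega(r/\log n)$ such that every product of at most $3+\log_2|N|$ factors $g^e$, with $g$ a commutator and $0\le e<R$, has norm at most $r/2$. Since $c_2$ is small, $R^3>K\beta$.

We claim that a commutator $g=[s_1,\ldots,s_j]$ of weight $j\ge2$ has order less than $R$ modulo $\gamma_{j+1}$. Commutation induces a multilinear map $(N/N')^j\to\gamma_j/\gamma_{j+1}$, which is trivial when its first two arguments agree. Thus $g^e\in\gamma_{j+1}$ whenever $s_1^e\in N'$ or $s_2^e\in\la s_1\ra N'$. If the claim failed, the $R^3$ elements $s_1^{e_1}s_2^{e_2}g^{e_3}$ with $0\le e_1,e_2,e_3<R$ would therefore be distinct, contrary to~\eqref{eq:ball}.

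Refine the lower central series to a series $N=N_0>N_1>\cdots>N_k=1$ with $N_{i-1}=\la g_i\ra N_i$, where $g_i$ is a commutator of weight $j$ if $\gamma_j\ge N_{i-1}>N_i\ge\gamma_{j+1}$. Then $k\le\log_2|N|$. Let $m_i=|N_{i-1}:N_i|$. The products $g_1^{e_1}\cdots g_k^{e_k}$ with $0\le e_i<m_i$ are distinct, and so~\eqref{eq:ball} gives
$$\prod_{i=1}^k\min\{m_i,R\}\le K\beta/h<R^3.$$
Hence at most two indices satisfy $m_i\ge R$. By the claim, for these indices $g_i$ has weight $1$, so that $g_i$ is short and $N_i\ge N'$. Choose short elements $a,b$ such that $\{a,b\}$ contains these $g_i$. Then
$$|\la a,b\ra N'/N'|\ge\prod_{m_i\ge R}m_i\ge\frac{|N|h}{K\beta}\ge\frac n{K^2\beta}.$$
Passing from $N/N'$ to $A$ loses a factor of at most $K^K$.
\end{proof}

\subsection{A map to a torus}

We now use this abelian group to map a part of $\Delta$ to a large torus in such a way that arcs have small displacement.

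\begin{proposition}
\label{pro:torus}
There are a subdigraph $\Sigma$ of $\Delta$, a nonempty set $Z\subseteq V(\Sigma)$, a Euclidean space $E$ of dimension $d\in\{1,2\}$, a lattice $L$ in $E$ of covolume $D=\Omega(rn/\beta^2)$, and a map $f\colon V(\Sigma)\to E/L$ with the following properties.
\begin{itemize}
\item[(i)] Each arc $(u,v)$ of $\Sigma$ has a {\em displacement} $\delta(u,v)\in E$ of length at most $2$ such that $f(v)-f(u)=\delta(u,v)+L$.
\item[(ii)] There are $y_1,\ldots,y_d\in E$ of length at most $1$, with $|\det(y_1,\ldots,y_d)|\ge1/(5K)$, such that for every $u\in Z$ and every $i$ some directed walk in $\Sigma$ of length at most $2K$ leads from $u$ to a vertex of $Z$ and has total displacement $y_i$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $a,b$ be as in Proposition~\ref{pro:abelian}. Take directed walks of length at most $2K$ from $o$ to $ao$ and to $bo$, and let $\Delta_0$ be the union of all their images under $N$. Then $N$ has at most $K$ orbits on the vertices of $\Delta_0$ and at most $4K$ orbits on its arcs, and the quotient of $\Delta_0$ by $N$ is strongly connected. Let $\Sigma$ be the part of $\Delta_0$ reachable from $o$, and let $Z=V(\Sigma)\cap No$.

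Choose representatives $o_1=o,o_2,\ldots$ of the vertex orbits and elements $u_j\in N$ so that $\Delta_0$ has directed walks of length less than $K$ from $o$ to $o_j$ and from $o_j$ to $u_jo$. In each arc orbit choose a representative and write it as $(o_i,go_j)$. List all the elements $u_j$, together with the element $gu_j$ for each arc orbit, as $s_1,\ldots,s_m$. Then $m\le5K$, and for each $p$ there is a directed walk $W_p$ in $\Delta_0$ of length at most $2K$ from $o$ to $s_po$.

Write $A$ additively. Let $\ZZ^m\to A$ be the homomorphism sending the standard basis vector $\mathbf e_p$ to $s_pY$. Denote its image by $A_0$ and its kernel by $J$. Label all arcs in the orbit of $(o_i,go_j)$ by $\mathbf e_p-\mathbf e_q$, where $s_p=gu_j$ and $s_q=u_j$. Since $Y$ contains all stabilisers, $\psi(go_j)=gY$ defines a map $\psi\colon V(\Delta_0)\to A$. The label of any arc $(u,v)$ is sent to $\psi(v)-\psi(u)$. Consequently $\psi$ maps $V(\Sigma)$ into $A_0$. In particular $aY,bY\in A_0$, and so the lattice $J$ has covolume $\det J=|A_0|=\Omega(n/\beta)$.

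Put $Q=\lfloor r/(20K^2)\rfloor$. As $r$ is large, $Q\ge2K+1$. The products $s_1^{e_1}\cdots s_m^{e_m}$ with $0\le e_p\le Q$ have norm at most $r/2$. By~\eqref{eq:ball} and the pigeonhole principle, $J$ has at least $Q^m/(K\beta)$ points in $[-Q,Q]^m$. Let $E_0$ be the real span of these points, let $J_0=J\cap E_0$, and let $d=m-\dim E_0$.

The space $E_0$ is spanned by vectors of $J_0$ of length $O(Q)$, and so the Voronoi cells of $J_0$ have diameter $O(Q)$. Comparing volumes, we see that $J_0$ has $O(Q^{m-d}/\det J_0)$ points in $[-Q,Q]^m$, where the zero lattice is given covolume $1$. Hence
\begin{equation}
\label{eq:det}
Q^d\det J_0=O(\beta).
\end{equation}
Since $J_0\subseteq\ZZ^m$, we have $\det J_0\ge1$. As $\beta\le c_2r^3$, it follows that $d\le2$. If $d=0$, then $J=J_0$ and $n/\beta=O(\beta)$, which is false. Thus $d\in\{1,2\}$.

Let $\pi$ be the orthogonal projection onto $E=E_0^\perp$. Then $L=\pi(J)$ is a lattice in $E$ of covolume $D=\det J/\det J_0$, which is $\Omega(rn/\beta^2)$ by~\eqref{eq:det}. Let $f$ be the composition of $\psi$ with the homomorphism $A_0\cong\ZZ^m/J\to E/L$ induced by $\pi$. Define the displacement of an arc to be the image of its label under $\pi$. Then (i) holds.

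The sum of the labels along $W_p$ differs from $\mathbf e_p$ by a vector of $J$ whose entries have absolute value at most $2K+1\le Q$. This vector lies in $E_0$. Hence $W_p$, and each of its images under $N$, has total displacement $\pi(\mathbf e_p)$. Finally, in an orthonormal basis of $E$ the matrix with columns $\pi(\mathbf e_1),\ldots,\pi(\mathbf e_m)$ has orthonormal rows. By the Cauchy--Binet formula, the squares of its $d\times d$ minors add up to $1$. One of these minors thus has absolute value at least $1/m$, and its columns give (ii).
\end{proof}

\subsection{Winding around the torus}

We can now prove Theorem~\ref{the:slow}. It suffices to show that $\cir(\Sigma)=\Omega(D)$. Note that $D$ is as large as we wish.

Suppose that $d=1$, so that $E/L$ is $\RR/D\ZZ$. Starting in $Z$, concatenate walks of displacement $y_1$ until one of their endpoints repeats. This gives a closed directed walk of nonzero displacement, and Proposition~\ref{pro:wind} yields $\cir(\Sigma)\ge D/2$.

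Let now $d=2$, and put $w=4K+1$ and $\kappa=1/(100Kw)$. Let $v$ be a shortest nonzero vector of $L$ and extend it to a basis $v,v'$ of $L$. By Minkowski's theorem, $|v|\le2\sqrt D$. Let $\xi\colon E\to\RR$ be the signed distance from the line $\RR v$, so that $\xi(L)=(D/|v|)\ZZ$. Since $|\det(y_1,y_2)|\le|\xi(y_1)|+|\xi(y_2)|$, we may assume that $|\xi(y_1)|\ge1/(10K)$. If $\kappa|v|<1$, then we compose $f$ and the displacements with $\xi$ and argue as in the case $d=1$, obtaining $\cir(\Sigma)\ge D/(2|v|)>\kappa D/2$. We may therefore assume that $\kappa|v|\ge1$.

We claim that $L$ has a primitive vector $\lambda$ which is a combination of $y_1$ and $y_2$ with positive coefficients and satisfies
\begin{equation}
\label{eq:lambda}
\kappa D/2\le|\lambda|<D/(2w).
\end{equation}
Since $3y_1=2(2y_1+y_2)-(y_1+2y_2)$, some $y\in\{2y_1+y_2,\,y_1+2y_2\}$ satisfies $|\xi(y)|\ge1/(10K)$. Change the signs of $\xi$ and $v'$, if necessary, so that $\xi(y)>0$ and $\xi(v')=D/|v|$. Let $q\ge1$ be a power of $2$ with $\kappa|v|/2<q\le\kappa|v|$. The line $qv'+\RR v$ contains the point $\alpha y$, where
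$$\alpha=\frac{qD}{|v|\xi(y)}\in[\kappa D/6,\,10K\kappa D].$$
Choose an odd integer $i$ for which $\lambda=qv'+iv$ is within distance $|v|$ of $\alpha y$. Then $\lambda$ is primitive and $|\lambda|\ge\xi(\lambda)\ge\kappa D/2$. Also $|\lambda|\le30K\kappa D+2\sqrt D<D/(2w)$. In the basis $y_1,y_2$, both coefficients of $\alpha y$ are at least $\alpha$. By Cramer's rule, those of $\lambda-\alpha y$ have absolute value at most $5K|v|\le10K\sqrt D<\alpha$. This proves the claim.

The vectors $y_1$ and $y_2$ lie on opposite sides of the line $\RR\lambda$ and have length at most $1$. There is thus an infinite sequence with terms in $\{y_1,y_2\}$ whose partial sums all lie within distance $1$ of this line. Concatenate the corresponding walks of Proposition~\ref{pro:torus}(ii) to an infinite directed walk $(u_0,u_1,\ldots)$, and let $p_j$ be the total displacement of its first $j$ steps. Then $f(u_j)-f(u_0)=p_j+L$, every $p_j$ lies within distance $w$ of $\RR\lambda$, and $|p_j|\to\infty$.

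Since $\lambda$ is primitive, the translates of $\RR\lambda$ by $L$ are spaced $D/|\lambda|>2w$ apart, and $L\cap\RR\lambda=\ZZ\lambda$. Hence $u_j=u_{j'}$ implies $p_j-p_{j'}\in\ZZ\lambda$. The component of $p_j$ in the direction of $\lambda$, taken modulo $|\lambda|$, therefore depends only on the vertex $u_j$. Denote it by $\varphi(u_j)$.

Some vertex is visited infinitely often, and so there are $j<j'$ with $u_j=u_{j'}$ and $p_j\ne p_{j'}$. We apply Proposition~\ref{pro:wind} to the closed walk $(u_j,\ldots,u_{j'})$, the map $\varphi$, and the components of the displacements in the direction of $\lambda$. Together with~\eqref{eq:lambda} this gives $\cir(\Sigma)\ge|\lambda|/2\ge\kappa D/4$. Theorem~\ref{the:slow} is proved.

\section{Answer to Question~\ref{que:main} and proof of Theorem~\ref{the:main}}
\label{sec:main}

Since $\cir(\Gamma)\ge2$ and we may decrease $c$, it suffices to consider large $n$. Let $r=\lceil(\log n)^{10}\rceil$. If $\beta(r)\ge C_1r^2(\log n)^6$, then Theorem~\ref{the:fast} gives $\cir(\Gamma)=\Omega(n/(\log n)^{25})$. Otherwise $\beta(r)=O((\log n)^{26})$, while $(r/\log n)^3\ge(\log n)^{27}$. Theorem~\ref{the:slow} then applies and gives
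$$\cir(\Gamma)\ge\frac{c_2rn}{\beta(r)^2}=\Omega\Bigl(\frac n{(\log n)^{42}}\Bigr).$$
This proves Theorem~\ref{the:main}.
\medskip

{\sc Remark.} In~\cite[Question~4.4]{BHMSY} it is asked whether the lengths of a longest directed path and a longest directed cycle in a vertex-transitive digraph are within a constant factor of each other. Theorem~\ref{the:main} shows that they are within a factor of $O((\log n)^{42})$, but it does not settle that question. We have not tried to optimise the exponent. Removing the logarithms altogether would need a further idea, because links of polylogarithmic length are kept apart in our proof only by being sparse.

\end{document}
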